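# Graham's pebbling conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Graham's conjecture (1989) asserts that the pebbling number satisfies $\pi(G\square H)\le\pi(G)\pi(H)$ for all connected graphs $G$ and $H$. We disprove it. We construct infinitely many bipartite graphs $G$ with $\pi(G\square G)>\pi(G)^2$, and infinitely many graphs $G$ with $\pi(G\square K_2)>2\pi(G)$. In both families the difference is unbounded and $\pi(G)=|V(G)|$. In particular, a Cartesian product of Class 0 graphs need not be Class 0. The graphs are explicit, and the proofs are self-contained and use no computation.

## 1. Introduction

A *configuration* on a connected graph $G$ places $c(v)\ge 0$ pebbles on each vertex $v$. A *move* removes two pebbles from a vertex and adds one pebble to a neighbour. A vertex is *reachable* if some sequence of moves leaves a pebble on it. The *pebbling number* $\pi(G)$ is the least $m$ such that every vertex is reachable from every configuration of $m$ pebbles. Write $|G|$ for the number of vertices. Then
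$$\pi(G)\ge\max\{|G|,\,2^{\operatorname{diam}G}\},$$
and $G$ is called *Class 0* if $\pi(G)=|G|$.

The central problem of the subject appears in its first paper, by Chung [2]. Here $\square$ denotes the Cartesian product.

**Graham's conjecture.** *For all connected graphs $G$ and $H$, $\ \pi(G\square H)\le\pi(G)\pi(H)$.*

### Previous results

A graph $G$ has the *2-pebbling property* if two pebbles can be moved to any vertex whenever the number of pebbles plus the number of occupied vertices exceeds $2\pi(G)$.

- Chung [2] proved the conjecture for products of paths, and when $G$ has the 2-pebbling property and $H$ is complete.
- Moews [7] proved it when $G$ has the 2-pebbling property and $H$ is a tree.
- It holds for products of cycles; see Snevily and Foster [11] and Herscovici [5].
- Czygrinow and Hurlbert [3] proved it for $n$-vertex graphs of minimum degree at least $C_0\,n/\log_2 n$, where $C_0$ is an absolute constant.
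- For arbitrary graphs, Asplund, Hurlbert and Kenter [1] proved $\pi(G\square H)\le(\pi(G)+|G|)\,\pi(H)\le2\pi(G)\pi(H)$. They also singled out the special case of whether products of Class 0 graphs are Class 0.

The search for a counterexample has concentrated on products of the 8-vertex Lemke graphs, which lack the 2-pebbling property. Computations on those products [6, 9] have not produced one.

### New results

**Theorem 1.** *For every positive multiple $d$ of $2^{29}$ there is a connected bipartite graph $G$ with $\pi(G)=|G|=2^d$ and*
$$\pi(G\square G)\ \ge\ \pi(G)^2+2^{-32}d^2 .$$

**Theorem 2.** *For every integer $N\ge56$ there is a connected graph $G$ with $\pi(G)=|G|=2^{176N}$ and*
$$\pi(G\square K_2)\ \ge\ 2\pi(G)+N .$$

Since $\pi(K_2)=2$, either theorem disproves Graham's conjecture, already for Class 0 factors. Theorem 2 shows that the 2-pebbling hypothesis cannot be removed from the theorems of Chung and Moews, even for the smallest nontrivial complete graph or tree. Our graphs have minimum degree at least $n/\log_2 n$, where $n=|G|$. Thus Theorem 1 also shows that the degree condition of Czygrinow and Hurlbert is best possible up to the constant.

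### The idea

Let $x$ and $r$ be at distance $d$. Put slightly fewer than $2^d$ pebbles on $x$, and one pebble on each vertex of a set $S$. These isolated pebbles cannot move alone, but pebbles travelling from $x$ can pick them up.

The last move into $r$ comes from one neighbour $z$ of $r$. In our graphs, the useful isolated pebbles are those on shortest paths from $x$ to $z$. The neighbours of $r$ therefore define a set family. To obtain $\pi(G)=2^d$, we arrange that some member of the family covers a good proportion of every *set* $S$.

In a product, the isolated pebbles project onto a factor as a *multiset*. A family can cover half of every set and still cover only a tiny proportion of some multiset. The Schreier family [10] does this. The same phenomenon separates the Hall ratio from the fractional chromatic number [4].

Section 2 contains two weight lemmas. Sections 3 and 4 turn a suitable set family into a Class 0 graph. Sections 5 and 6 prove the two theorems.

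## 2. Two weight lemmas

The first lemma is standard.

**Lemma 3.** *Let $v_0v_1\dots v_k$ be a path, and give a pebble on $v_i$ the value $2^i$. If the pebbles on the path have total value at least $m2^k$, where $m$ is a positive integer, then $m$ pebbles can be placed on $v_k$.*

*Proof.* Make as many moves as possible from $v_0$ to $v_1$, then from $v_1$ to $v_2$, and so on. By induction, when its turn comes, $v_j$ holds $\lfloor\sum_{i\le j}2^{i-j}c(v_i)\rfloor$ pebbles. ∎

The second lemma modifies the usual weight function by discounting pebbles that cannot move unaided, in the spirit of an invariant used by Moews [8, §8]. Call an integer-valued function $p$ on the vertices of a graph *Lipschitz* if it changes by at most 1 along each edge. A *peak* of $p$ is a vertex none of whose neighbours has a strictly larger value of $p$.

**Lemma 4.** *Let $p$ be Lipschitz and let $Z$ be a set of peaks of $p$. Then no move increases*
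$$\Phi(c)=\sum_{v\notin Z}2^{p(v)}c(v)+\sum_{v\in Z}2^{p(v)}\max\{c(v)-1,0\}.$$

*Proof.* A move from $v$ to $v'$ increases the term of $v'$ by at most $2^{p(v')}$. If $v\notin Z$, the term of $v$ decreases by $2^{p(v)+1}\ge2^{p(v')}$. If $v\in Z$, then $c(v)\ge2$ before the move, so the term of $v$ decreases by at least $2^{p(v)}\ge2^{p(v')}$. ∎

## 3. The graphs

The construction takes the following data:

- a finite set $I$ and a family $\mathcal F$ of nonempty subsets of $I$ whose union is $I$;
- for each $i\in I$, integers $e_i\in\{1,2\}$ and $m_i\ge1$;
- an integer $L\ge40$. We put $d=4L$.

**Vertices.** Every vertex $v$ has a *level* $\ell(v)\in\{0,\dots,d\}$.

- There is a vertex $x$ of level $0$ and a vertex $r$ of level $d$.
- For each $i\in I$ there is a *strand* $V_i$. It has $m_i$ *entrance* vertices of level $e_i$, and one vertex of each level $e_i+1,\dots,L-1$.
- For each $F\in\mathcal F$ there is a *tail* $T_F$. It has one vertex of each level $L,\dots,d-1$.

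Let $X$ be the set of all these vertices. We require
$$|X|\le2^{L-2}.\tag{1}$$

Add $2^d-|X|$ further vertices, which form the *spine*. Divide them as equally as possible into *layers* $Y_1,\dots,Y_{d-1}$, where $Y_j$ has level $j$. Put $Y_0=\{x\}$. With $M=\min_{1\le j<d}|Y_j|$, we have
$$\frac{2^d}{d}\le M\le\frac{2^d}{d-1},\qquad |Y_j|\le\frac{2^{d+1}}{d}.\tag{2}$$

**Edges.** The edges of $G$ are exactly the following.

1. Every vertex of level $j\ge1$ is joined to all of $Y_{j-1}$.
2. Within each strand and each tail, vertices of consecutive levels are joined.
3. The last vertex of $V_i$ is joined to the first vertex of $T_F$ whenever $i\in F$. The last vertex of every tail is joined to $r$.
4. Every strand vertex of level 1 is joined to all of $Y_1$.

The graph $G$ has $2^d$ vertices, and $\ell$ is Lipschitz. If all $e_i=2$, rule 4 adds no edges and $G$ is bipartite.

A path is *monotone* if the level increases by one at each step. A vertex *faces* a layer if it is adjacent to all of that layer. The following properties are immediate.

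- **(G1)** Every vertex $v$ lies on a monotone path from $x$ to $r$ whose vertices strictly between $x$ and $v$ are in the spine.
- **(G2)** A monotone path starting in $V_i$ can leave $V_i$ only by entering a tail $T_F$ with $i\in F$. A monotone path can leave a tail only by passing from its last vertex to $r$.
- **(G3)** The vertex $r$ faces $Y_{d-1}$. Every other vertex faces at least one of $Y_1,\dots,Y_{d-2}$.

For (G3), note that $x$ faces $Y_1$ and the vertices of $Y_1$ face $Y_2$. By (G3) and (2), $G$ has minimum degree at least $2^d/d$.

For a vertex set $S$ put $w(S)=\sum_{v\in S}2^{\ell(v)}$, and for $F\subseteq I$ put $V_F=\bigcup_{i\in F}V_i$. The covering condition we need is the following.

> **(H)** For every set $S$ of strand vertices there is $F\in\mathcal F$ with $w(S\cap V_F)\ge|S|$.

**Proposition 5.** *If (1) and (H) hold, then $\pi(G)=|G|=2^d$.*

## 4. Proof of Proposition 5

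Fix a configuration $c$ of $2^d$ pebbles and an unoccupied target $z$. Since $\pi(G)\ge|G|$, it suffices to show that $z$ is reachable.

Divide the pebbles on each vertex into *pairs* and at most one *single*. Let $t$ be the number of pairs and $q$ the number of singles. Let $s_j$ be the number of singles on $Y_j$, and put $s=s_1+\dots+s_{d-1}$. Then
$$2t+q=2^d,\qquad q\le s+|X|.\tag{3}$$
Also $t\ge1$, because $z$ is unoccupied. A pair *faces* a layer if its vertex does.

### Moving along the spine

For $1\le j\le d-1$ and integers $k\ge0$, put
$$f_j(k)=\max\{k,\,2k-s_j\}.$$

**Claim.** *Any $(f_1\circ\dots\circ f_j)(k)$ pairs, each facing one of $Y_1,\dots,Y_j$, can be used together with the singles on these layers to create $k$ pairs on $Y_j$.*

*Proof.* One pair facing $Y_j$ can turn any single on $Y_j$ into a pair. Two pairs facing $Y_j$ can create a pair there without a single. So $f_j(k)$ pairs facing $Y_j$ suffice. This proves the case $j=1$.

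For $j>1$, let $g=f_1\circ\dots\circ f_{j-1}$, and suppose that $a$ of the given pairs face $Y_j$. We may assume $a<f_j(k)$. Since $g$ is strictly increasing and integer-valued, the number of other pairs is
$$g(f_j(k))-a\ge g(f_j(k)-a).$$
By induction they create $f_j(k)-a$ pairs on $Y_{j-1}$. These face $Y_j$, so we now have $f_j(k)$ pairs facing $Y_j$. ∎

The same argument works in the opposite direction. Define
$$\lambda_j=(f_1\circ\dots\circ f_j)(1),\qquad \rho_j=(f_{d-1}\circ f_{d-2}\circ\dots\circ f_j)(1).$$
Suppose $z$ faces $Y_j$. Then one pair on $Y_j$ reaches $z$. Every pair faces some layer by (G3), so $z$ is reachable if any one of the following holds:
$$t\ge\lambda_j+\rho_j-1;\qquad j=1\text{ and }t\ge\rho_1;\qquad j=d-1\text{ and }t\ge\lambda_{d-1}.\tag{4}$$

### Step 1: the case $s>2^{d-2}$

If every $s_j$ is positive, then all $\lambda_j$ and $\rho_j$ equal 1, and (4) applies. Otherwise some layer has no single. Then $q\le2^d-M$, so $t\ge M/2$.

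Call $Y_j$ *rich* if $s_j\ge M/8$. By (2), the layers that are not rich contain at most $2^{d-3}$ singles in total. The rich layers therefore contain more than $2^{d-3}$ singles, and by (2) their number $R$ is at least $d/16$. Since $d\ge160$, we have $2^R\ge4d$. Hence
$$2^{d-1-R}\le M/8 .$$

Each $f_j$ at most doubles its argument, and $f_j(k)=k$ if $Y_j$ is rich and $k\le M/8$. Evaluating the compositions one map at a time gives $\lambda_j,\rho_j\le2^{d-1-R}\le M/8$ for every $j$. So (4) applies.

### Step 2: reduction to few singles

Now let $s\le2^{d-2}$. By (1) and (3), $t\ge2^{d-2}+4$. If $z$ faces some $Y_j$ with $2\le j\le d-2$, then
$$\lambda_j+\rho_j\le2^j+2^{d-j}\le2^{d-2}+4,$$
and (4) applies. By (G3), we may therefore assume that $z$ faces $Y_1$ or that $z=r$.

Each of $\rho_1$ and $\lambda_{d-1}$ is computed by applying all $d-1$ maps $f_j$. If some map leaves its argument unchanged, the result is at most $2^{d-2}$. Otherwise every map acts as $k\mapsto2k-s_j$, and the result is at most $2^{d-1}-s$. Thus
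$$\rho_1,\ \lambda_{d-1}\le\max\{2^{d-2},\,2^{d-1}-s\}=2^{d-1}-s .$$
If $s\ge|X|$, then (3) gives $t\ge2^{d-1}-s$, and (4) applies. So we may assume $s<|X|$, and hence
$$q<2^{L-1}.\tag{5}$$

Fix a vertex $y_j\in Y_j$ for each $1\le j\le d-1$.

### Step 3: $z$ faces $Y_1$

In this step we use monotone paths backwards, starting from $r$. A pebble of level $j$ on such a path has value $2^{d-j}$.

Let $k$ be the number of pairs not on $r$. By (G3), each can be moved to some $y_j$ with $1\le j\le d-2$, where it yields value at least 4. The path $r,y_{d-1},\dots,y_1$ then carries value at least $2t+2k$. If $2k\ge q$, this is at least $2^d$. Lemma 3 puts two pebbles on $y_1$, and we reach $z$.

Suppose instead that $2k<q$, and return to the original configuration. The number $m$ of pebbles not on $r$ satisfies $m<2q<2^L$. If $z\ne x$, then $\operatorname{dist}(r,z)\le d-1$ by (G1), and $c(r)\ge2^{d-1}$, so $z$ is reachable.

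It remains to treat $z=x$. If some occupied vertex has level at most $d-L$, a monotone $x$–$r$ path through it has value at least $2^d-m+2^L\ge2^d$, and Lemma 3 applies.

Otherwise, treat each pebble not on $r$ as follows. If its level is $j$, spend $2^{d-j}<2^L$ pebbles from $r$ to bring it a partner, and move the resulting pair to $y_{j-1}$. This turns $2^{d-j}+1$ pebbles into value $2^{d-j+1}$. In total we spend fewer than $2^{2L}\le c(r)$ pebbles from $r$. The path $r,y_{d-1},\dots,y_1,x$ now has value at least $2^d$, so $x$ is reachable.

### Step 4: $z=r$

Now a pebble of level $j$ has value $2^j$. By Lemma 3, it suffices to gather value $2^d$ on one monotone path from $x$ to $r$. We use the following observation.

> $(*)$ Let $k\ge L$, and let $P$ be a monotone $x$–$r$ path whose vertices of levels $1,\dots,k-1$ are in the spine. Then each pair of level at most $k$ can contribute value at least 2 to $P$.

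Indeed, a pair on $P$ already does so. Any other such pair faces one of $Y_1,\dots,Y_{k-1}$, so it can be moved to a vertex of $P$ other than $x$.

**(a) Some occupied vertex has level at least $L$.** Take an occupied vertex $v$ of maximum level, and take $P$ through $v$ as in (G1). Each pebble on $v$ has value at least $2^L$. Whether $v$ holds a single or a pair, $(*)$ gives total value at least $2t+2^L$. This is at least $2^d$ by (3) and (5).

From now on, all pebbles have level less than $L$.

**(b) Some strand vertex holds at least $2^{L-2}$ pairs, or the spine holds at least $2^{L-2}$ pairs in total.** We can use $2^{L-2}$ such pairs to put a pebble on a vertex $v$ of level $L$. For a strand vertex, move them along a monotone path. For the spine, move each pair from its layer $Y_j$ to $y_{j+1}$, where it yields value at least 4, and apply Lemma 3 to reach $y_L$.

Take $P$ through $v$ as in (G1). By $(*)$ and (5), we obtain value at least
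$$2(t-2^{L-2})+2^L=2t+2^{L-1}\ge2^d .$$

**(c) Neither (a) nor (b) holds.** There are then fewer than $|X|2^{L-2}$ pairs away from $x$. By (1) and (5), fewer than $2^{2L}$ pebbles are away from $x$, so $c(x)\ge2^{2L}$.

Let $S$ be the set of strand vertices carrying a single, and choose $F$ by (H). Let $P$ be the path $x,y_1,\dots,y_{L-1}$ followed by $T_F$ and $r$. Let $v$ be the first vertex of $T_F$.

Consider a single of level $j$ on the spine or on $S\cap V_F$. It lies on a monotone path from $x$ to $v$. By Lemma 3, this single and $2^L-2^j$ pebbles from $x$ produce one pebble on $v$. The value of that pebble exceeds the value taken from $x$ by $2^j$.

Do this for all such singles. It uses at most $q2^L\le c(x)$ pebbles from $x$. Then apply $(*)$ to the original pairs away from $x$. If there are $t'$ of them, the value on $P$ is at least
$$c(x)+2t'+s+w(S\cap V_F)\ \ge\ c(x)+2t'+s+|S|\ =\ 2^d .$$

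Thus $r$ is reachable, and Proposition 5 is proved. ∎

## 5. The square: proof of Theorem 1

Put $N=d/8$, which is a multiple of $2^{26}$, and put $L=2N$. Take $I=\{1,\dots,N\}$, with $e_i=2$ and $m_i=1$ for all $i$. Let $\mathcal F$ be the Schreier family
$$\mathcal F=\{F\subseteq I:\ F\ne\emptyset,\ |F|\le\min F\}.$$
Then $|X|\le2+NL+3L\,2^N\le2^{L-2}$, so (1) holds. The resulting graph $G$ is bipartite.

### Condition (H)

Let $S$ be a nonempty set of strand vertices. Let $S_j$ be the set of indices $i$ such that the level-$j$ vertex of $V_i$ is in $S$. Since $\sum_{j\ge2}2^{1-j}=1$, some $j$ satisfies $|S_j|\ge2^{1-j}|S|$.

Let $F$ consist of the $\lceil|S_j|/2\rceil$ largest elements of $S_j$. Then $\min F\ge\lfloor|S_j|/2\rfloor+1\ge|F|$, so $F\in\mathcal F$. Moreover,
$$w(S\cap V_F)\ge2^j|F|\ge|S| .$$
By Proposition 5, $\pi(G)=|G|=2^d$.

### A configuration on $G\square G$

Let $a_i$ be the entrance of $V_i$. Put $N_0=N/2^{26}$ and $K=N_0N=2^{-32}d^2$. Define
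$$D=\{(a_i,a_j):\ i,j\in I,\ ij\le K\}.$$
For $i\ge N_0$ we have $K/i\le N$. Since $26\ln2>18$ and $N\le K$,
$$|D|\ \ge\ \sum_{i=N_0}^N\Big(\frac Ki-1\Big)\ \ge\ K\ln\frac N{N_0}-N\ \ge\ 17K .$$
On the other hand, every $F\in\mathcal F$ satisfies
$$\big|\{(a_i,a_j)\in D:\ i\in F\}\big|\ \le\ \sum_{i\in F}\frac Ki\ \le\ \frac{K|F|}{\min F}\ \le\ K.\tag{6}$$

Place one pebble on each vertex of $D$, and $2^{2d}-16K-1$ pebbles on $(x,x)$. This configuration has at least $2^{2d}+K-1$ pebbles. It remains to show that $(r,r)$ is unreachable.

### The target is unreachable

Suppose $(r,r)$ is reachable. Then two pebbles can be placed on one of its neighbours. The configuration is symmetric in the two coordinates, so we may assume that this neighbour is $(z,r)$, where $\ell(z)=d-1$.

If $z$ lies in a tail, let $F$ be the index set of that tail. If $z\in Y_{d-1}$, let $F=\emptyset$. By (G2), there is no monotone path from $a_i$ to $z$ unless $i\in F$. Hence
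$$\operatorname{dist}(a_i,z)\ge d-3\ \text{ for all } i,\qquad \operatorname{dist}(a_i,z)\ge d-2\ \text{ for } i\notin F.\tag{7}$$

On $G\square G$ define
$$p_1(u,v)=2d-1-\operatorname{dist}(u,z)-\operatorname{dist}(v,r),\qquad p_2(u,v)=\min\{\ell(u)+\ell(v),\,4\}.$$
Both functions are Lipschitz, and so is $p=\max\{p_1,p_2\}$. We have $p(x,x)=0$ and $p(z,r)=2d-1$. By (7), $p=4$ on $D$.

Let $Z=\{(a_i,a_j)\in D:\ i\notin F\}$. By (7), $p_1\le3$ on $Z$. So $p\le4$ at every neighbour of a vertex of $Z$, and $Z$ consists of peaks.

Apply Lemma 4. The pebbles on $Z$ initially contribute nothing. By (6), the initial value of $\Phi$ is at most
$$(2^{2d}-16K-1)+16K<2^{2d}.$$
But two pebbles on $(z,r)$ give $\Phi\ge2^{2d}$, a contradiction. Therefore $\pi(G\square G)\ge2^{2d}+K$. ∎

## 6. The product with an edge: proof of Theorem 2

Let $I$ be the disjoint union of sets $A,B,C$ with
$$|A|=4,\qquad|B|=23N,\qquad|C|=20N .$$
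For $i\in A$, take $e_i=2$ and $m_i=3N$. For $i\in B\cup C$, take $e_i=m_i=1$. Let $\mathcal F$ consist of all nonempty subsets $F\subseteq I$ of the following two types.

- **Type I:** $F\cap A=\emptyset$ and $|F\cap B|+2|F\cap C|\le33N$.
- **Type II:** $|F\cap A|=1$ and $|F\setminus A|\le7N$.

Every one-element subset of $I$ is in $\mathcal F$. Put $L=44N$, so that $d=176N$. Each level contains at most $55N$ strand vertices. Hence
$$|X|\le2+55NL+3L\,2^{43N+4}\le L\,2^{43N+6}\le2^{L-2},$$
and (1) holds.

### Condition (H)

Let $S$ be a set of strand vertices, and put $\alpha=|S\cap V_A|$.

Suppose first that $\alpha\ge13N$. The set $V_A$ has $12N$ vertices of level 2 and four vertices on each later level. So the largest level $j$ occurring in $S$ satisfies $j\ge N/4+2\ge16$. Consequently
$$|S|\le55Nj\le220j^2\le2^j .$$
We may take $F=\{i\}$, where $V_i$ contains a level-$j$ vertex of $S$.

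Now suppose $\alpha\le13N-1$. Put $n_i=|S\cap V_i|$. Let $B'\subseteq B$ and $C'\subseteq C$ be the sets of indices with $n_i>0$, and let $\beta=|B'|$ and $\gamma=|C'|$. For $i\in B'\cup C'$,
$$w(S\cap V_i)\ge2+4(n_i-1)\ge2n_i.\tag{8}$$
Put $k=\lfloor(33N-\beta)/2\rfloor$, and note that $k\ge5N\ge\gamma/4$. There are three cases.

*(i) $\beta+\gamma\le14N$.* Choose $i_0\in A$ with $n_{i_0}\ge\alpha/4$, so that $w(S\cap V_{i_0})\ge\alpha$. Let $F$ consist of $i_0$ and the $\lceil(\beta+\gamma)/2\rceil$ indices of $B'\cup C'$ with the largest $n_i$. This set has Type II. By (8),
$$w(S\cap V_F)\ge\alpha+\sum_{i\in B'\cup C'}n_i=|S| .$$

*(ii) $\beta+\gamma>14N$ and $k\ge\gamma$.* The set $F=B'\cup C'$ has Type I, and $\sum_{i\in F}n_i\ge\beta+\gamma>\alpha$. By (8), $w(S\cap V_F)\ge2\sum_{i\in F}n_i\ge|S|$.

*(iii) $\beta+\gamma>14N$ and $k<\gamma$.* Let $F$ consist of $B'$ and the $k$ indices of $C'$ with the largest $n_i$. This set has Type I. Put $E=\sum_{i\in B'\cup C'}(n_i-1)$. Since $k\ge\gamma/4$, the indices in $F$ account for at least $E/4$ of this sum. Also $\beta+2k\ge33N-1\ge\alpha+\gamma$. By (8),
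$$w(S\cap V_F)\ge2(\beta+k)+E\ge\alpha+\beta+\gamma+E=|S| .$$

So (H) holds, and Proposition 5 gives $\pi(G)=|G|=2^d$.

### A configuration on $G\square K_2$

Write the vertices of $G\square K_2$ as $(v,\varepsilon)$ with $\varepsilon\in\{0,1\}$, and put $h(v,\varepsilon)=\ell(v)+\varepsilon$. Let $D$ consist of

- $(v,0)$ for every entrance $v$ of a strand indexed by $A\cup B$;
- $(v,1)$ for every entrance $v$ of a strand indexed by $A\cup C$.

Then $|D|=24N+23N+20N=67N$. Place one pebble on each vertex of $D$, and $2^{d+1}-66N-1$ pebbles on $(x,0)$. The total is $2^{d+1}+N-1$. It remains to show that $(r,1)$ is unreachable.

Suppose it is reachable, and take a shortest sequence of moves reaching it. No move increases $W=\sum_u2^{h(u)}c(u)$. Initially
$$W=2^{d+1}-66N-1+(144+46+80)N<2^{d+1}+2^L,$$
and finally $W\ge2^{d+1}$. A move from $u$ that does not increase $h$ lowers $W$ by at least $2^{h(u)}$. Therefore:
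$$\text{every move from a vertex }(v,\varepsilon)\text{ with }\ell(v)\ge L\text{ increases }h.\tag{9}$$

Regard each move as consuming two individual pebbles and creating a new one. By minimality, every created pebble except the last is consumed by a later move. So every move begins a chain of moves, each consuming the pebble created by the one before, that ends with the final move into $(r,1)$.

By (9) and (G2), a chain that enters $T_F\times\{0,1\}$ stays there until it passes to $(r,0)$ or $(r,1)$. Its second coordinate does not decrease during this time.

We will apply Lemma 4 to a subgraph containing all the moves. For a strand vertex $v$, put
$$\sigma(v)=\begin{cases}\ell(v)&\text{if $v$ is an entrance,}\\ \ell(v)-1&\text{otherwise.}\end{cases}$$
The edge rules give two properties.

- **(S1)** Along an edge within a strand, $\sigma$ changes by at most 1. It does not change along such an edge at an entrance.
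- **(S2)** If a strand vertex $v$ is adjacent to $y$, where $y$ is $x$ or a spine vertex, then $\ell(y)\in\{\sigma(v)-1,\sigma(v)\}$.

### Case 1: the final move comes from $(z,1)$, where $\ell(z)=d-1$

No chain passes through $(r,0)$, since by (9) its next move would enter $(r,1)$. So the only tail that can be used is the one containing $z$. Let $U$ be the index set of this tail, or let $U=\emptyset$ if $z$ is in the spine. Delete both copies of every other tail. The strands $V_i$ with $i\notin U$ now have no edges to tails.

On the remaining graph define
$$p(v,\varepsilon)=\begin{cases}\sigma(v)&\text{if } v\in V_i,\ i\in(A\cup B)\setminus U,\\ \sigma(v)+\varepsilon&\text{if } v\in V_i,\ i\in C\setminus U,\\ \ell(v)+\varepsilon&\text{otherwise.}\end{cases}$$
By (S1) and (S2), $p$ is Lipschitz. Let $Z=\{(v,\varepsilon)\in D:\ v\notin V_U\}$. The following table lists the values of $p$ at the vertices of $Z$ and at all their neighbours. It shows that $Z$ consists of peaks.

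| Index in | Vertex of $Z$ | Its value | Other copy of $v$ | Next strand vertex | Copies of $x$ or of $Y_1$ |
|---|---|---|---|---|---|
| $A$ | $(v,\varepsilon)$ | 2 | 2 | 2 | $1+\varepsilon$ |
| $B$ | $(v,0)$ | 1 | 1 | 1 | 0 or 1 |
| $C$ | $(v,1)$ | 2 | 1 | 2 | 1 or 2 |

The initial contribution of $D$ to $\Phi$ is
$$36N|U\cap A|+2|U\cap B|+4|U\cap C| .$$
This is at most $66N$ if $U$ is empty or has Type I. It is at most $36N+28N=64N$ if $U$ has Type II. So initially $\Phi<2^{d+1}$. Since $p(r,1)=d+1$, this contradicts Lemma 4.

### Case 2: the final move comes from $(r,0)$

By (9) and minimality, exactly two moves enter $(r,0)$. Every chain, apart from the final move by itself, passes through one of them. Hence at most two tails are used, and only their copies with $\varepsilon=0$.

Let $U$ be the union of the index sets of the tails used. Delete $(r,1)$ and all unused copies of tails. The moves before the last one lie in the remaining graph and put two pebbles on $(r,0)$.

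On this graph define
$$p(v,\varepsilon)=\begin{cases}\sigma(v)&\text{if $v$ is a strand vertex, and $\varepsilon=1$ or $v\notin V_U$,}\\ \ell(v)&\text{otherwise.}\end{cases}$$
The vertices covered by the first line have no remaining edges to tails. By (S1), (S2) and $|\sigma-\ell|\le1$, the function $p$ is Lipschitz.

Let $Z$ consist of the vertices $(v,\varepsilon)\in D$ with $\varepsilon=1$ or $v\notin V_U$. Both copies of an entrance have the same value of $p$. Together with (S1) and (S2), this shows that $Z$ consists of peaks.

The initial contribution of $D$ to $\Phi$ is now
$$12N|U\cap A|+2|U\cap B| .$$
If $|U\cap A|\le1$, this is at most $12N+46N=58N$. If $|U\cap A|=2$, then $U$ is the union of two sets of Type II, and the contribution is at most $24N+28N=52N$.

So again $\Phi<2^{d+1}$ initially. Two pebbles on $(r,0)$ give $\Phi\ge2^{d+1}$, contradicting Lemma 4.

Thus $(r,1)$ is unreachable, and $\pi(G\square K_2)\ge2^{d+1}+N$. ∎

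## 7. Remaining questions

Together with [1], our results give
$$1<\sup_{G,H}\frac{\pi(G\square H)}{\pi(G)\pi(H)}\le2 .$$
The excess that we prove is only polylogarithmic in $\pi(G)$. We leave open the value of this supremum, and whether $\pi(G\square H)\le(1+o(1))\,\pi(G)\pi(H)$ as both graphs grow.

Our graphs are very large, and their parameters were chosen to keep the proofs short. We do not know the order of the smallest counterexample. In particular, our results do not decide the case of the Lemke graphs.
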